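\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jm}{\langle\mu\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Reynolds Stresses Generated by Smooth\\ Three-Dimensional Fluid Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sz\'ekelyhidi and Wiedemann proved that every measure-valued solution of the incompressible Euler equations is generated by weak solutions. DiPerna and Majda had devised this notion, however, to describe limits of smooth flows and of flows with vanishing viscosity. We show that in three dimensions such limits locally obey no further constraint on their mean velocity and Reynolds stress. Every smooth strict subsolution is, in a tube around any of its particle paths, the weak limit of smooth solutions of the unforced Euler equations, with exactly the prescribed stress and without concentration. It is also a vanishing viscosity limit of smooth unforced Navier--Stokes flows in that tube. The proof rests on a family of exact solutions which are supported in a thin straight pipe and carry a flux that varies in time.
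\end{abstract}

\section{Introduction}

We study the incompressible Euler equations in three space dimensions,
\begin{equation}\label{euler}
\begin{aligned}
\partial_tv+\dv(v\otimes v)+\nabla p&=0\\
\dv v&=0,
\end{aligned}
\end{equation}
together with the Navier--Stokes equations, in which the first right hand side is replaced by $\varepsilon\Delta v$. Suppose $(v_n)$ is a sequence of solutions of either system, with $\varepsilon\to0$ in the second case, which is bounded in $L^q$ for some $q>2$. Along a subsequence we then have $v_n\rightharpoonup U$ and $v_n\otimes v_n\rightharpoonup U\otimes U+R$. The \emph{Reynolds stress} $R$ is positive semidefinite, and for some pressure $P$
\begin{equation}\label{sub}
\begin{aligned}
\partial_tU+\dv(U\otimes U+R)+\nabla P&=0\\
\dv U&=0.
\end{aligned}
\end{equation}
We call a solution $(U,R)$ of \eqref{sub} with $R\geq0$ a \emph{subsolution}, and we call it \emph{strict} if $R>0$. In the theory of DiPerna and Majda \cite{dipernamajda}, $U$ and $R$ are the barycentre and the covariance of a measure-valued solution. They are the only moments of the Young measure which enter the equations.

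If the $v_n$ are allowed to be weak solutions, nothing more can be said about the limit. Building on the convex integration method of De Lellis and Sz\'ekelyhidi \cite{euler1,euler2}, Sz\'ekelyhidi and Wiedemann \cite{sw} showed that weak solutions generate every measure-valued solution of bounded energy. It was later proved that every smooth strict subsolution is generated by H\"older continuous solutions, first with exponent below $1/5$ \cite{danerisz} and then below $1/3$ \cite{bdsv}; see \cite{highdim} for a survey. Admissible weak solutions are now known to exist for all $L^2$ data \cite{demmel}, and the first two moments of an admissible subsolution can be attained without changing the initial datum \cite{armegioiu}. For positive viscosity, H\"older continuous Euler flows are limits of weak Navier--Stokes solutions which need not belong to Leray's class \cite{bv}. A local weak closure theorem in the Navier--Stokes setting, based on compactly supported perturbations of the relaxed linear system, appears in the recent preprint \cite{rigidity}.

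Much less is known about the limits of \emph{smooth} flows. The examples in \cite{dipernamajda} come from special families of exact solutions, such as shear flows. Asymptotic expansions as in \cite{cheverry} give approximate solutions with oscillations of large amplitude. Such oscillations at scale $\delta$ are typically unstable with a growth rate of order $1/\delta$, which makes it hard to pass to exact solutions on a time interval independent of $\delta$. Smooth flows also transport vorticity and conserve energy locally, and one might expect this to leave a trace on the pair $(U,R)$. Our main result says that locally it does not (see Definition \ref{d:gen} for the precise mode of convergence):

\begin{thm}\label{main}
Let $(U,R)$ be a smooth strict subsolution on a relatively open set $\Omega\subset\R^3\times[0,T]$. Let $X:[0,T]\to\R^3$ satisfy $\dot X=U(X,t)$ and have its graph in $\Omega$, and let $2<q<\infty$. Then there is $L>0$ such that on the tube
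\[
\mathcal D=\bigl\{(x,t):\ 0\le t\le T,\ x\in X(t)+[-L,L]^3\bigr\}
\]
there exist $C^\infty$ solutions $v_n$ of \eqref{euler}, bounded in $L^\infty_tL^q_x$, with
\[
v_n\rightharpoonup U\quad\text{and}\quad v_n\otimes v_n\rightharpoonup U\otimes U+R
\]
uniformly in time.
\end{thm}

The tube does not depend on $n$, the time $T$ need not be small, and no analyticity, symmetry or stability is assumed. Every point of $\Omega$ lies on some arc of a particle path, so every smooth strict subsolution is a limit of smooth flows near each of its points. Thus \eqref{sub} and the sign of $R$ are the only local restrictions on smooth limits with nondegenerate stress. In particular, no local closure relation between the Reynolds stress and the mean flow holds for all limits of smooth solutions.

The region can be made as large as we please at the price of an isotropic stress, which does not affect \eqref{sub}:

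\begin{thm}\label{large}
Let $(U,R)$ be a smooth solution of \eqref{sub} on $\R^3\times[0,T]$, with $R$ symmetric but of arbitrary sign. Let $2<q<\infty$ and $L>0$. For every sufficiently large constant $c$, the pair $(U,R+c\,\Id)$ is generated on $[-L,L]^3\times[0,T]$, in the sense of Theorem \ref{main}, by smooth solutions of \eqref{euler}.

In particular, every smooth divergence-free field $U(x,t)$ is on this set the weak limit of smooth Euler flows which are bounded in $L^\infty_tL^q_x$.
\end{thm}

For stationary flows a simpler version of the argument works globally on the torus. An $h$-principle for stationary weak solutions was established in \cite{choffrut}.

\begin{thm}\label{steady}
Let $(U,R)$ be a smooth time-independent solution of \eqref{sub} on $\T^3$, with $R$ symmetric. For every sufficiently large $c$ there are smooth stationary solutions $v_n$ of \eqref{euler} on $\T^3$ such that
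\[
v_n\overset{*}{\rightharpoonup}U\quad\text{and}\quad v_n\otimes v_n\overset{*}{\rightharpoonup}U\otimes U+R+c\,\Id\quad\text{in }L^\infty(\T^3).
\]
In particular, every smooth divergence-free field on $\T^3$ is a weak* limit of smooth stationary Euler flows.
\end{thm}

All of these limits are also vanishing viscosity limits:

\begin{cor}\label{ns}
In Theorems \ref{main} and \ref{large} the sequence $(v_n)$ may be replaced by a family $(v^\varepsilon)$ of smooth solutions of the unforced Navier--Stokes equations, defined for all small $\varepsilon>0$ and converging as $\varepsilon\to0$. The same holds in Theorem \ref{steady}, with time-dependent solutions on $\T^3\times[0,T]$ for any given $T<\infty$.
\end{cor}

We avoid the instabilities mentioned above by working with exact solutions throughout. The Mikado flows of Daneri and Sz\'ekelyhidi \cite{danerisz} are sums of stationary flows in disjoint straight pipes. In convex integration their amplitudes are modulated, and the resulting error is passed on to the next step. We construct instead an exact pipe flow whose amplitude varies in time. Its core is the classical flow of Taylor \cite{taylor} and Culick \cite{culick}. This flow continually exchanges its fluid along the axis, and so can bring in a signal that has been stored far away. Its pressure is quadratic along the axis, and we connect it to fluid at rest through infinitely many swirling shells. Solutions which are affine in one coordinate have a long history, see e.g.\ \cite{gfd}, and swirl also plays a key role in the compactly supported steady flows of Gavrilov \cite{gavrilov}, see also \cite{clv}. To our knowledge the shielded unsteady pipe is new. We then superpose pipes in infinitely many directions. The device of keeping pipes out of the shadows of other pipes is related to the placement technique in \cite{bmnv}.

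Finally, we should state what is not proved here. Theorems \ref{main} and \ref{large} are interior results, and the flows exchange fluid with the exterior of the region. This is the setting of boundary control \cite{glass}, with the additional requirements of a uniform energy bound and a prescribed stress. We also prescribe only the first two moments, and not the entire Young measure as in \cite{sw}. We do not decide whether every subsolution of constant total energy on $\T^3$ is generated by smooth periodic solutions. That would imply that data with arbitrarily long-lived smooth solutions are dense in $L^2$, the property on which generic well-posedness in two dimensions is based \cite{galeati}.\\

The paper is organised as follows. Section \ref{prelim} fixes the notion of convergence and introduces the pipe flows. Section \ref{proofs} contains the proofs. In Section \ref{smoothing} we reduce the problem to finite systems of pipes, and in Section \ref{superposition} we identify a large class of limits of such systems. Section \ref{dominant} shows that this class contains all subsolutions with a dominant stress, and the theorems are deduced in Section \ref{conclusion}.

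\section{Preliminaries}\label{prelim}

\subsection{Basic Notation}

We write $Q=[-1,1]^3$. The norm $\norm{\cdot}_N$ is the $C^N$ norm in $(x,t)$ on the domain of the function in question. For a unit vector $e$ we set $\Pi_e=e\otimes e$, and we call $e$ \emph{rational} if it is parallel to a vector in $\Z^3$. For $K\in L^1(\R)$ we put $\hat K(\omega)=\int K(\sigma)e^{-i\omega\sigma}d\sigma$, so that $K*e^{i\omega\,\cdot}=\hat K(\omega)e^{i\omega\,\cdot}$.

\subsection{Generation of Subsolutions}

\begin{defn}\label{d:gen}
Let $\mathcal D$ be a tube as in Theorem \ref{main}, with time slices $\mathcal D_t$, and let $q>2$. A sequence $(v_n)$ \emph{generates} $(U,R)$ on $\mathcal D$ if $\sup_{n,t}\norm{v_n(t)}_{L^q(\mathcal D_t)}<\infty$ and, with $\Sigma=U\otimes U+R$,
\begin{equation}\label{conv}
\sup_t\Bigl|\int_{\mathcal D_t}\zeta\,(v_n-U)\,dx\Bigr|+\sup_t\Bigl|\int_{\mathcal D_t}\zeta\,(v_n\otimes v_n-\Sigma)\,dx\Bigr|\to0
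\end{equation}
for every $\zeta\in C(\mathcal D)$.
\end{defn}

Since $q>2$, there is no concentration. A subsequence therefore generates a classical Young measure, with barycentre $U$ and covariance $R$. On sets of pairs $(U,\Sigma)$ which are bounded in $L^\infty_t(L^q_x\times L^{q/2}_x)$, the convergence \eqref{conv} is metrizable, because countably many $\zeta$ suffice. We may thus extract diagonal sequences.

\subsection{Pipe Flows}\label{pipes}

\subsubsection{The Radial Profile}

\begin{lem}\label{profile}
There are functions $\psi\in C^{2,1}([0,\infty))$ and $A\in C^{1,1}([0,\infty))$, $A\ge0$, with the following properties.
\begin{enumerate}
\item[a)] $\psi(m)=\sin m$ and $A=0$ on $[0,2\pi]$, and $\psi=A=0$ on $[8,\infty)$.
\item[b)] $\psi A'=2\psi'A$.
\item[c)] The function $H=\psi'^2-\psi\psi''$ is $C^1$, and $H'=-A/(2m^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\ell_j=j^{-2}$, $m_1=2\pi$ and $m_{j+1}=m_j+\ell_j$. Then $m_j\uparrow m_\infty<8$. For $y\in[0,1]$ let
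\[
W_j(y)=\frac{m_jy}{m_j+\ell_jy},\qquad\text{so that}\qquad 0\le W_j\le1,\quad W_j'=\frac{m_j^2}{(m_j+\ell_jy)^2}\ge\frac12 .
\]
Let $\lambda_j\in[\pi^2,\pi^2+1]$ be the first Dirichlet eigenvalue of $-\frac{d^2}{dy^2}+W_j$ on $(0,1)$, and let $Y_j$ be the eigenfunction with $Y_j'(0)=1$. Since $Y_j''=(W_j-\lambda_j)Y_j$, the $Y_j$ are bounded in $C^3$. Hence $\int_0^1Y_j^2\,dy$ is bounded away from zero. Multiplying the equation by $2Y_j'$ and integrating, we obtain
\[
Y_j'(1)^2=1-\int_0^1W_j'Y_j^2\,dy\le\vartheta^2
\]
with a constant $\vartheta<1$ independent of $j$.

Set $b_1=1$ and $b_{j+1}=b_jY_j'(1)$, so that $|b_j|\le\vartheta^{j-1}$. On $[m_j,m_{j+1}]$ define
\[
\psi(m)=b_j\ell_jY_j\Bigl(\frac{m-m_j}{\ell_j}\Bigr),\qquad A=2m_j^2\ell_j^{-3}\psi^2 .
\]
Use a) on $[0,2\pi]$, and set $\psi=A=0$ on $[m_\infty,\infty)$. At each $m_j$ the one-sided values of $\psi,\psi'',A,A'$ vanish and those of $\psi'$ agree. On the $j$-th interval, $\psi$, $A$ and their derivatives up to order three are $O(j^C\vartheta^j)$. This gives the asserted regularity, including at $m_\infty$.

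Property b) holds because $A$ is a constant multiple of $\psi^2$ on each interval. On the $j$-th interval we have $\psi''=a\psi$ for a function $a$ with $a'=m_j^2\ell_j^{-3}m^{-2}$. Therefore $H'=-a'\psi^2=-A/(2m^2)$ there. Moreover $H=1$ on $[0,2\pi]$, $H=0$ on $[m_\infty,\infty)$, and $H$ is continuous. This proves c).
\end{proof}

For $\pi<m<2\pi$ we introduce the variable $\sigma(m)=\log|\tan(m/2)|$, which decreases from $+\infty$ to $-\infty$. We denote the inverse function by $m(\sigma)$. On this interval
\begin{equation}\label{sigma}
\psi\sigma'=1,\qquad \psi=-\sech\sigma,\qquad\psi'=-\tanh\sigma,\qquad |dm|=\sech\sigma\,d\sigma .
\end{equation}
We also fix a smooth $\chi\geq0$ with $\chi=1$ on $[0,8]$ and $\chi=0$ on $[9,\infty)$.

\subsubsection{The Exact Solution}

A pipe is specified by the following data:
\begin{itemize}
\item a line with unit direction $e$, and numbers $\delta,s>0$;
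\item a function $F\in C_c^\infty(\R)$;
\item a smooth function $G\ge0$ on $\R$, equal to $0$ near $-\infty$ and to $1$ near $+\infty$.
\end{itemize}
Let $(r,\theta)$ be polar coordinates around the line, and put $z=x\cdot e$ and $m=r^2/(2\delta^2)$. Define
\[
(w,h)(m,t)=\begin{cases}
(0,\,0)&m\le\pi,\\
\bigl(\sech\sigma\,F(st-\sigma),\ G(st-\sigma)\bigr)&\pi<m<2\pi,\\
(0,\,\chi(m))&m\ge2\pi .
\end{cases}
\]
These functions are smooth: for $t$ in a bounded interval they are constant near $m=\pi$ and near $m=2\pi$. The \emph{pipe} is the field $v=v_re_r+v_\theta e_\theta+v_ze$ with
\begin{equation}\label{pipe}
v_r=\frac{s\delta^2\psi(m)}{r},\qquad v_\theta=\sqrt{\frac{s^2z^2A(m)+h^2}{2m}},\qquad v_z=w-sz\psi'(m).
\end{equation}
We associate with it the pressure
\begin{equation}\label{pressure}
p=-\frac{s^2z^2}{2}H(m)-\frac{v_r^2}{2}-\int_m^\infty\frac{h^2(m',t)}{4m'^2}\,dm' .
\end{equation}
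Both $v$ and $p$ vanish outside the cylinder $\{m\le9\}$, whose radius is $\sqrt{18}\,\delta$. They are smooth for $m<2\pi$, including on the axis, and also for $m>m_\infty$. Since $h=1$ on $[2\pi,8]$, they are locally $C^{1,1}$ everywhere. Moreover
\begin{equation}\label{pointwise}
|v|\le C\bigl(1+s|z|+s\delta+\norm F_\infty+\norm G_\infty\bigr).
\end{equation}

To describe the averages of a pipe we use the positive, exponentially decaying kernels
\[
K_1=\tfrac19\sech^2\sigma,\qquad K_2=\tfrac19\sech^3\sigma,\qquad K_3=\frac{\sech\sigma}{36\,m(\sigma)},
\]
and the constants $\alpha=\frac19\int_0^9\psi'^2dm$ and $\beta=\frac1{36}\int_{2\pi}^9\chi^2m^{-1}dm$.

\begin{prop}\label{p:pipe}
The pair \eqref{pipe}--\eqref{pressure} is a classical solution of \eqref{euler} on $\R^3\times\R$. For fixed $z$ and $t$, the mean values of $v$ and $v\otimes v$ over the disc $\{m\le9\}$ are $V$ and $M+O(s^2\delta^2)$, where
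\begin{equation}\label{means}
\begin{aligned}
V&=(K_1*F)(st)\,e,\\
M&=B+\bigl[(K_2*F^2)(st)-sz\,(K_1'*F)(st)\bigr]\Pi_e+(K_3*G^2)(st)\,(\Id-\Pi_e),\\
B&=\alpha s^2z^2\,\Id+\beta\,(\Id-\Pi_e).
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
We have $r^{-1}\partial_r(rv_r)=s\psi'=-\partial_zv_z$, so $v$ is divergence-free. On axisymmetric scalars the material derivative is $D_t=\partial_t+s\psi\partial_m+v_z\partial_z$. Since $v_r$ depends on $r$ only, the momentum equations read
\[
D_t(rv_\theta)=0,\qquad D_tv_z+\partial_zp=0,\qquad\partial_m\Bigl(p+\frac{v_r^2}2\Bigr)=\frac{v_\theta^2}{2m}.
\]

By \eqref{sigma}, every function of $st-\sigma$ is annihilated by $D_t$. Since also $\psi\chi'=0$, we get $D_th=0$. By Lemma \ref{profile}b) and because $wA=0$,
\[
D_t(z^2A)=sz^2(\psi A'-2\psi'A)+2zwA=0 .
\]
As $rv_\theta=\delta(s^2z^2A+h^2)^{1/2}$, the first equation follows. Next,
\[
D_tv_z=s^2zH+\bigl(\partial_tw+s\psi\partial_mw-s\psi'w\bigr).
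\]
The bracket vanishes, because $w=-\psi F(st-\sigma)$ on $(\pi,2\pi)$ and $w=0$ elsewhere. This is the second equation. The third is Lemma \ref{profile}c).

Averaging $v$ and $v\otimes v$ in $\theta$ gives $v_ze$ and $v_z^2\Pi_e+\frac12(v_r^2+v_\theta^2)(\Id-\Pi_e)$, and we have $v_r=O(s\delta)$. It remains to average with respect to $\frac19dm$ on $(0,9)$. Since $\int_0^9\psi'dm=0$, the relations \eqref{sigma} give the formula for $V$ and show that $v_z^2$ has mean
\[
\alpha s^2z^2-sz\,(K_1'*F)(st)+(K_2*F^2)(st).
\]
Finally,
\[
\int_0^9\frac{A}{4m}\,dm=-\frac12\int_0^9mH'\,dm=\frac12\int_0^9H\,dm=\int_0^9\psi'^2\,dm .
\]
Hence $\frac12v_\theta^2$ has mean $\alpha s^2z^2+\beta+(K_3*G^2)(st)$.
\end{proof}

The \emph{background} $B$ does not depend on $F$ and $G$, and $\dv B$ is a gradient.

\begin{defn}
A \emph{pipe system} is a finite sum of pipes with rational directions whose closed cylinders are pairwise disjoint. We require in addition that any two non-parallel cylinders remain disjoint when one of them is translated by a vector in $\Z^3$.

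For fixed $q>2$ and $K>0$, let $\mathcal G_K$ be the closure, with respect to the convergence \eqref{conv} on $Q\times[0,1]$, of the set of pairs $(v,v\otimes v)$ such that $v$ is a pipe system with $\sup_{t\in[0,1]}\norm{v(t)}_{L^q(Q)}\le K$.
\end{defn}

\section{Proof of Theorems \ref{main} and \ref{large}}\label{proofs}

Both theorems follow by a change of variables from the next statement, which is proved in Sections \ref{superposition} and \ref{dominant}.

\begin{prop}\label{key}
For every $q\in(2,\infty)$ there are $N\in\mathbb N$ and $C_*>0$ with the following property. Let $(U,R)$ be a smooth solution of \eqref{sub} on $3Q\times[0,1]$. Suppose that $R=R_0(t)+R_1(x,t)$ with smooth symmetric $R_0,R_1$ and
\begin{equation}\label{dom}
R_0(t)\ge C_*\bigl(1+\norm U_N^2+\norm{R_1}_N\bigr)\Id\qquad\text{for all }t\in[0,1].
\end{equation}
Then $(U,U\otimes U+R)\in\mathcal G_K$ for some $K$.
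\end{prop}

No bound on the size or on the derivatives of $R_0$ is required.

\subsection{From Pipe Systems to Smooth Solutions}\label{smoothing}

A pipe system is an exact solution on all of $\R^3\times\R$, but its velocity is only $C^{1,1}$. The system is fixed in the following lemma, so its instabilities affect only the constants.

\begin{lem}\label{l:smooth}
Let $v$ be a pipe system and $\eta>0$. There is a $C^\infty$ solution of \eqref{euler} on $\frac32Q\times[0,1]$ which differs from $v$ by less than $\eta$ at every point. For every sufficiently small $\varepsilon>0$ there is also a $C^\infty$ solution of the Navier--Stokes equations with this property.
\end{lem}

\begin{proof}
\textbf{Step 1. Closing the pipes.} For a rational direction $e$, the projection of $\Z^3$ onto $e^\perp$ is a discrete lattice. So if $\Lambda$ is a large integer, the cylinders project to disjoint embedded solid tori in $\T_\Lambda=\R^3/\Lambda\Z^3$, and no new translate of a cylinder meets $2Q$. On each solid torus the coordinate $z$ is defined modulo a period of length at least $\Lambda$. Choose a smooth function $Z(z)$ with this period such that $Z(z)=z$ for $|z|\le4$.

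In \eqref{pipe} and \eqref{pressure} replace $z$ by $Z(z)$, and multiply the radial velocity in \eqref{pipe} by $Z'(z)$. Summing over the pipes, we obtain a divergence-free field $\tilde v$ and a function $\tilde p$ on $\T_\Lambda$, and $\tilde v=v$ on $2Q$. The force
\[
f=\partial_t\tilde v+\tilde v\cdot\nabla\tilde v+\nabla\tilde p
\]
vanishes on $2Q$.

We claim that $f$ is smooth in $t$ with values in $C^{1,1}(\T_\Lambda)$. Only the region $2\pi\le m\le8$ of each pipe needs attention. There $m$-derivatives fall on the velocity only in the form $\psi\partial_m$. Hence the components of $f$ are smooth functions of $m,z,t$ and of
\[
\psi,\quad\psi',\quad A,\quad H,\quad\psi\psi''=\psi'^2-H,\quad\psi A'=2\psi'A,\quad H'=-A/(2m^2).
\]
All of these are $C^{1,1}$ by Lemma \ref{profile}.

\smallskip
\noindent\textbf{Step 2. Regularizing.} Let $u^\rho$ be the maximal smooth solution of the forced Euler equations on $\T_\Lambda$ whose datum and force are the spatial mollifications of $\tilde v(0)$ and $f$ at scale $\rho$. For small $\rho$ the force vanishes on $\frac32Q$.

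Consider an initial subinterval of $[0,1]$ on which $\norm{\nabla u^\rho}_\infty\le1+\sup_t\norm{\nabla\tilde v}_\infty$. The vorticity $\omega$ of $u^\rho$ satisfies
\[
\norm{\omega\cdot\nabla u^\rho}_{C^{1/2}}\le C\norm{\nabla u^\rho}_\infty\norm{\omega}_{C^{1/2}}
\]
by Schauder's estimate. The H\"older estimate for the transport equation and Gronwall's inequality therefore bound $u^\rho$ in $C^{1,1/2}$ on this interval, independently of $\rho$; cf.\ \cite[Chapter 4]{mb}. The $L^2$ estimate for the difference of two solutions involves only $\norm{\nabla\tilde v}_\infty$ and gives $\norm{u^\rho-\tilde v}_{L^2}\le C\rho$. By interpolation, $\norm{u^\rho-\tilde v}_{C^1}=o(1)$ as $\rho\to0$, uniformly on the interval.

For small $\rho$ the assumed gradient bound is thus never attained. A smooth solution can be continued as long as its gradient stays bounded \cite{bkm}. Hence $u^\rho$ is smooth on $[0,1]$, and $u^\rho\to\tilde v$ uniformly.

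\smallskip
\noindent\textbf{Step 3. Adding viscosity.} Fix $\rho$, and solve the Navier--Stokes equations on $\T_\Lambda$ with the same datum and force. The $H^3$ norm $y$ of the difference from $u^\rho$ satisfies $y'\le C_\rho(y+y^2+\varepsilon)$ and $y(0)=0$; cf.\ \cite{constantin}. For small $\varepsilon$ the viscous solution is therefore smooth on $[0,1]$, and it converges uniformly to $u^\rho$ as $\varepsilon\to0$.
\end{proof}

\subsection{Superposition of Pipes}\label{superposition}

We shall need infinitely many directions. In order to keep the velocities bounded in $L^q$, the volume fraction reserved for the $j$-th direction should decay only polynomially in $j$.

\begin{lem}\label{packing}
Let $J\subset\mathbb N$ be finite, and let $\xi_j\in\Z^3\setminus\{0\}$ satisfy $|\xi_j|\le j$ for $j\in J$. Then there are numbers $d_j\ge2^{-10}j^{-12}$ and open $\Z^3$-periodic sets $E_j^n\subset\R^3$, $n\in\mathbb N$, with the following properties.
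\begin{enumerate}
\item[a)] For each $n$, the sets $E^n_j$, $j\in J$, are pairwise disjoint.
\item[b)] $E^n_j$ is a union of lines parallel to $\xi_j$, and its boundary has measure zero.
\item[c)] $\mathbf 1_{E_j^n}\overset*\rightharpoonup d_j$ in $L^\infty(\R^3)$ as $n\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $|E|$ for the density of a periodic set $E$. Let $\rho_i=1/(8i^4)$ and
\[
T_i=\{x:\ \dist(x,\R\xi_i+\Z^3)<\rho_i\}.
\]
This set contains the balls of radius $\rho_i$ around the lattice points, so $|T_i|\ge\rho_i^3$.

For $j<i$ choose $\eta_{ij}\in\Z^3\setminus\{0\}$ orthogonal to $\xi_i$ and $\xi_j$, with $|\eta_{ij}|\le i^2$. We may take $\xi_i\times\xi_j$ or, if this vanishes, the cross product of $\xi_i$ with a suitable coordinate vector. The shadow
\[
S_{ij}=\{x:\ \dist(\eta_{ij}\cdot x,\Z)\le\rho_i|\eta_{ij}|\}
\]
contains $T_i$, is invariant under translations along $\xi_j$, and satisfies $|S_{ij}|\le1/(4i^2)$. Put
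\[
E_j^n=\bigl\{x:\ n^jx\in T_j\ \text{ and }\ n^ix\notin S_{ij}\text{ for all }i\in J,\ i>j\bigr\}.
\]
Then a) and b) hold.

For bounded periodic functions $f_i$, the product $\prod_if_i(n^ix)$ converges weakly* to the product of the mean values. Indeed, this is clear for trigonometric polynomials, and the general case follows by passing to Fej\'er means. Hence c) holds with
\[
d_j=|T_j|\prod_{i\in J,\,i>j}(1-|S_{ij}|)\ge\rho_j^3\Bigl(1-\frac{\pi^2}{24}\Bigr)\ge2^{-10}j^{-12}.\qedhere
\]
\end{proof}

A \emph{family with index} $j\in\mathbb N$ consists of
\begin{itemize}
\item a direction $e_j=\xi_j/|\xi_j|$, where $\xi_j\in\Z^3\setminus\{0\}$ and $|\xi_j|\le j$;
\item a rate $s_j\ge1$ and a weight $0<\varphi_j\le2^{-11}j^{-12}$;
\item bounded continuous functions $F_j(x,\tau)$ and $G_j(x,\tau)\ge0$ on $\R^3\times\R$, which are invariant under translations of $x$ along $e_j$.
\end{itemize}
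We define $V_j(x,t)$, $M_j(x,t)$ and $B_j(x)$ by \eqref{means}, where the convolutions act in $\tau$.

\begin{prop}\label{super}
Suppose we are given at most countably many families with distinct indices, and that
\begin{equation}\label{summable}
K^q:=\sum_j\varphi_j\bigl(s_j+\norm{F_j}_\infty+\norm{G_j}_\infty\bigr)^q<\infty .
\end{equation}
Then $\bigl(\sum_j\varphi_jV_j,\sum_j\varphi_jM_j\bigr)\in\mathcal G_{CK}$, where $C$ depends only on $q$.
\end{prop}

\begin{proof}
By \eqref{summable} both series converge uniformly on $Q\times[0,1]$. Since $\mathcal G_{CK}$ is closed, we may assume that there are only finitely many families. Take $E^n_j$ and $d_j$ from Lemma \ref{packing}, and fix $n$ for the moment.

Divide the plane $e_j^\perp$ into closed squares of side $b$. Keep those squares which lie in $E_j^n$ and for which the prism over the square, in direction $e_j$, meets $Q$. Through the centre $y$ of each of them we place a pipe with direction $e_j$ and rate $s_j$. We choose its radius so that it occupies the fraction $\varphi_j/d_j\le\frac12$ of the square. Its cross-section then lies in the interior of the square. As its profiles $F,G$ we take functions as in Section \ref{pipes} which are within $b$ of $F_j(y,\cdot)$ and $G_j(y,\cdot)$ on $[-1/b,1/b]$, and which are bounded by $\norm{F_j}_\infty+1$ and $\norm{G_j}_\infty+1$. Since the sets $E^n_j$ are disjoint and $\Z^3$-periodic, the sum $v^{n,b}$ of all these pipes is a pipe system.

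Let $b\to0$. The kernels in \eqref{means} are integrable. By Proposition \ref{p:pipe}, the mean of $(v^{n,b},v^{n,b}\otimes v^{n,b})$ over a cross-section of one of the prisms is therefore $\frac{\varphi_j}{d_j}(V_j,M_j)+o(1)$, uniformly for $|z|\le2$ and $t\in[0,1]$. The fields $v^{n,b}$ are uniformly bounded on $Q\times[0,1]$ by \eqref{pointwise}, and the prisms exhaust $E^n_j\cap Q$ up to a null set. Thus, in the sense of \eqref{conv},
\begin{equation}\label{blimit}
(v^{n,b},v^{n,b}\otimes v^{n,b})\to\sum_j\frac{\varphi_j}{d_j}\mathbf 1_{E_j^n}\,(V_j,M_j).
\end{equation}
For small $b$ the estimate \eqref{pointwise} also yields
\[
\sup_t\int_Q|v^{n,b}|^q\,dx\le C\sum_j\frac{\varphi_j}{d_j}\,\mathcal L^3(E_j^n\cap4Q)\bigl(s_j+\norm{F_j}_\infty+\norm{G_j}_\infty\bigr)^q .
\]
For large $n$ the right hand side is at most $(CK)^q$, by Lemma \ref{packing}c). So the limit in \eqref{blimit} belongs to $\mathcal G_{CK}$. Now let $n\to\infty$ and use Lemma \ref{packing}c) once more. The convergence is uniform in $t$, because $V_j$ and $M_j$ are uniformly continuous on $Q\times[0,1]$.
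\end{proof}

\subsection{Subsolutions with a Dominant Stress}\label{dominant}

\subsubsection{Decomposition into Modes}

Let $\Xi_0$ consist of the six vectors $(1,\pm1,0)$, $(1,0,\pm1)$, $(0,1,\pm1)$. The matrices $\xi\otimes\xi$, $\xi\in\Xi_0$, form a basis of the symmetric matrices, and their sum is $4\,\Id$. Consequently, every symmetric matrix close enough to $\Id$ is a combination of them with positive coefficients.

For $k\in\Z^3\setminus\{0\}$ let $\Xi_k$ consist of the nonzero vectors $k\times\xi$, $\xi\in\Xi_0$. We use the following two facts, valid for every $k\in\Z^3$, with $e=\xi/|\xi|$ and $\xi$ ranging over $\Xi_k$.
\begin{itemize}
\item Every vector $a$ with $a\cdot k=0$ is a linear combination of the $e$, with coefficients bounded by $C|a|$.
\item Every symmetric matrix $S$ with $Sk=0$ is a linear combination of the $\Pi_e$, with coefficients bounded by $C|S|$.
\end{itemize}
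Here $C$ is an absolute constant. For $k\ne0$, let $\mathcal J$ be the cross product with $k/|k|$. Then $a=\mathcal J(\mathcal J^Ta)$ and $S=\mathcal J(\mathcal J^TS\mathcal J)\mathcal J^T$, and it suffices to expand the brackets using $\Xi_0$.

A \emph{mode} is a triple $\mu=(k,l,\xi)$ with $k\in\Z^3$, $l\in\Z$ and $\xi\in\Xi_k$. We write
\[
\jm=1+|k|+|l|,\qquad e_\mu=\xi/|\xi|,\qquad\Pi_\mu=e_\mu\otimes e_\mu .
\]
Note that $\sum_\mu\jm^{-5}<\infty$, and that $k\cdot x$ is constant along $e_\mu$.

\begin{lem}\label{modes}
Let $n\ge8$ be an integer.
\begin{enumerate}
\item[a)] Let $U$ be smooth and divergence-free on $3Q\times[0,1]$. Then on $2Q\times[0,1]$
\[
U=\sum_\mu\re\bigl(c_\mu e^{i(k\cdot x+lt)}\bigr)e_\mu,\qquad|c_\mu|\le C_n\norm U_n\jm^{3-n}.
\]
\item[b)] Let $\Theta$ be a smooth symmetric matrix field on $2Q\times[0,1]$ whose divergence is a gradient. Then on $Q\times[0,1]$
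\[
\Theta=\sum_\mu\re\Bigl(\bigl(a_\mu\Pi_\mu+b_\mu(\Id-\Pi_\mu)\bigr)e^{i(k\cdot x+lt)}\Bigr),
\]
where $|a_\mu|+|b_\mu|\le C_n\norm\Theta_n\jm^{3-n}$.
\end{enumerate}
\end{lem}

\begin{proof}
We extend the fields $2\pi$-periodically in all four variables while preserving the constraints. In time we use a linear extension operator which is bounded in every $C^n$ \cite{seeley}, followed by a cutoff. This commutes with spatial derivatives, so only the extension in space has to be discussed.

a) We have $U=\curl\Psi$ with $\Psi(x,t)=\int_0^1\tau\,U(\tau x,t)\times x\,d\tau$. Multiply $\Psi$ by a cutoff which equals $1$ on $2Q$ and is supported in $3Q$, take the curl, and extend periodically. The Fourier coefficients of the resulting field are orthogonal to $k$ and bounded by $C_n\norm U_n\jm^{1-n}$. Now expand them using $\Xi_k$.

b) There is a smooth function $\varpi$ with $\norm\varpi_{n-1}\le C_n\norm\Theta_n$ such that $S=\Theta+\varpi\,\Id$ is divergence-free. We represent $S$ by Maxwell's stress functions. For $\{a,b,c\}=\{1,2,3\}$ put $\Phi_c=-\int_0^{x_a}\!\int_0^{x_b}S_{ab}$, and define
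\[
\mathcal M(\Phi)_{ab}=-\partial_a\partial_b\Phi_c,\qquad\mathcal M(\Phi)_{aa}=\partial_b^2\Phi_c+\partial_c^2\Phi_b .
\]
The field $\mathcal M(\Phi)$ is symmetric and divergence-free for every $\Phi$. Thus $S-\mathcal M(\Phi)$ is diagonal and divergence-free, which means that its $a$-th entry does not depend on $x_a$.

Cut off $\Phi$ and $\varpi$ outside $Q$. Cut off the $a$-th diagonal entry of $S-\mathcal M(\Phi)$ in the two variables on which it depends. This produces periodic extensions of $S$ and $\varpi$ from $Q$ whose $C^{n-3}$ norms are at most $C_n\norm\Theta_n$, and the extension of $S$ is divergence-free. Its Fourier coefficients therefore satisfy $\hat Sk=0$ and can be expanded in the $\Pi_\mu$. For the coefficients of $\varpi\,\Id$ we use $\Id=\Pi_\mu+(\Id-\Pi_\mu)$ with one choice of $\xi\in\Xi_k$.
\end{proof}

\subsubsection{Proof of Proposition \ref{key}}

Fix an integer $n_0\ge q+48$, and put $N'=n_0+3$ and $N=n_0+12$. Constants $C$ below depend only on $q$. We abbreviate $\Gamma=1+\norm U_N^2+\norm{R_1}_N$ and $\lambda=C_*\Gamma/2$, where $C_*$ will be chosen in the last step.

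\smallskip
\noindent\textbf{Step 1. Rates and weights.} Choose $\kappa\in(0,1]$ such that $|\hat K_i(\omega)|\ge\frac12\hat K_i(0)$ for $|\omega|\le\kappa$ and $i=1,2,3$. To each mode $\mu$ we attach three families, labelled $(\mu,0)$, $(\mu,+)$ and $(\mu,-)$. They have direction $e_\mu$, and their common rate and weight are
\[
s_\mu=\jm/\kappa,\qquad\varphi_\mu=c_0\jm^{-n_0}.
\]
There are $O(\rho^4)$ modes with $\jm\le\rho$. Hence these families can be given distinct \emph{even} indices $j$ with $|\xi|\le j\le C\jm^4$. Since $n_0\ge48$, the condition on the weights holds if $c_0$ is a small constant. Also
\begin{equation}\label{rates}
\sum_\mu\varphi_\mu s_\mu^q\le C .
\end{equation}
The total background $\Sigma^0=3\sum_\mu\varphi_\mu B_\mu$ of these families is a quadratic polynomial in $x$ with coefficients bounded by $C$, and $\dv\Sigma^0$ is a gradient. It does not depend on the profiles, which we choose in Steps 3 and 4. We write $\omega_\mu=l/s_\mu$, so that $|\omega_\mu|\le\kappa$.

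\smallskip
\noindent\textbf{Step 2. The dominant part of the stress.} By \eqref{dom}, the matrix $R_0(t)-\lambda\,\Id$ is positive definite. We use a standard decomposition which goes back to Nash \cite{nash}. Any positive definite matrix $S$ equals $\frac14\sum_{\xi\in\Xi_0}S^{1/2}\xi\otimes S^{1/2}\xi$, and the six summands form a basis. After a slight perturbation of the vectors, it follows that all matrices near $S$ are positive combinations of six fixed matrices $\Pi_e$ with rational $e$, and the coefficients are linear in the matrix. A partition of unity in $t$ now gives a finite sum
\[
R_0(t)-\lambda\,\Id=\sum_i\rho_i(t)\,\Pi_{e_i}\qquad\text{on }[0,1],
\]
with rational $e_i$ and $0\le\rho_i\in C_c^\infty(\R)$.

For each $i$ we introduce two further families with direction $e_i$ and large \emph{odd} indices, all indices being distinct. They have a common rate $s$, a common weight $\varphi$, and the profiles
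\[
F=\pm\Bigl(\frac{\rho_i(\tau/s)}{2\varphi\hat K_2(0)}\Bigr)^{1/2},\qquad G=0 .
\]
The terms in \eqref{means} which are linear in $F$ cancel within each pair. So the pair contributes no mean velocity, and it contributes the second moment
\[
2\varphi B+\rho_i^s(t)\,\Pi_{e_i},\qquad\text{where}\quad\rho_i^s(t)=\frac1{\hat K_2(0)}\int K_2(\sigma)\,\rho_i(t-\sigma/s)\,d\sigma .
\]
We have $\rho_i^s\to\rho_i$ in $C^{N'}$ as $s\to\infty$. Choose first $s$ large and then $\varphi$ small. The total contribution of the odd families then becomes
\[
\Sigma^1=R_0-\lambda\,\Id+E,
\]
where $\norm E_{N'}\le1$ on $2Q\times[0,1]$ and $\dv E$ is a gradient.

\smallskip
\noindent\textbf{Step 3. The mean velocity.} Take $c_\mu$ from Lemma \ref{modes}a) with $n=N$. Give the family $(\mu,0)$ the profiles $G=0$ and
\[
F_\mu(x,\tau)=\re\Bigl(\frac{c_\mu\,e^{i(k\cdot x+\omega_\mu\tau)}}{\varphi_\mu\hat K_1(\omega_\mu)}\Bigr).
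\]
Their amplitudes are at most $C\norm U_N\jm^{-9}$. By \eqref{means}, these families together have mean velocity $U$ on $2Q\times[0,1]$. Apart from the background, their second moment is
\[
\Sigma^2=\sum_\mu\varphi_\mu\bigl[(K_2*F_\mu^2)(x,s_\mu t)-s_\mu(x\cdot e_\mu)\,(K_1'*F_\mu)(x,s_\mu t)\bigr]\Pi_\mu .
\]
Each derivative in $x$ or $t$ costs a factor $C\jm$. Therefore, on $2Q\times[0,1]$,
\[
\norm{\Sigma^2}_{N'}\le C\sum_\mu\jm^{N'-n_0}\bigl(\norm U_N^2\jm^{-18}+\norm U_N\jm^{-8}\bigr)\le C\Gamma .
\]
Since $F_\mu$ is constant along $e_\mu$, the divergence of the $\mu$-th term of $\Sigma^2$ is $-\varphi_\mu s_\mu(K_1'*F_\mu)(x,s_\mu t)\,e_\mu$. This is minus the time derivative of the $\mu$-th term of $U$. Hence
\begin{equation}\label{momentum}
\partial_tU+\dv\Sigma^2=0\qquad\text{on }2Q\times[0,1].
\end{equation}

\smallskip
\noindent\textbf{Step 4. The remaining stress.} On $2Q\times[0,1]$ define
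\[
\Theta=U\otimes U+R_1-\Sigma^0-\Sigma^2-E,
\]
so that
\begin{equation}\label{split}
U\otimes U+R=\Sigma^0+\Sigma^1+\Sigma^2+\Theta+\lambda\,\Id .
\end{equation}
Then $\norm\Theta_{N'}\le C\Gamma$, and $\dv\Theta$ is a gradient by \eqref{sub} and \eqref{momentum}. Lemma \ref{modes}b) with $n=N'$ provides coefficients with $|a_\mu|+|b_\mu|\le C\Gamma\jm^{-n_0}$. Put
\[
a'_\mu=a_\mu/\hat K_2(\omega_\mu),\qquad b_\mu'=b_\mu/\hat K_3(\omega_\mu).
\]
The constant matrix
\[
S=\sum_\mu\Bigl(|a_\mu'|\,\hat K_2(0)\,\Pi_\mu+|b'_\mu|\,\hat K_3(0)\,(\Id-\Pi_\mu)\Bigr)
\]
satisfies $|S|\le C\Gamma$, with $C$ independent of $C_*$. We now fix $C_*$ so large that
\[
\lambda\,\Id-S=\sum_\mu\gamma_\mu\Pi_\mu,
\]
where $\gamma_\mu\ge0$, and $\gamma_\mu=0$ except for the six modes with $k=0$ and $l=0$. Give the families $(\mu,\pm)$ the profiles
\begin{align*}
F&=\pm(2\varphi_\mu)^{-1/2}\Bigl(\frac{\gamma_\mu}{\hat K_2(0)}+|a'_\mu|+\re\bigl(a'_\mu e^{i(k\cdot x+\omega_\mu\tau)}\bigr)\Bigr)^{1/2},\\
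G&=(2\varphi_\mu)^{-1/2}\Bigl(|b'_\mu|+\re\bigl(b'_\mu e^{i(k\cdot x+\omega_\mu\tau)}\bigr)\Bigr)^{1/2}.
\end{align*}
These are continuous, and they are bounded uniformly in $\mu$. Again the terms linear in $F$ cancel. Apart from the background, these families contribute on $Q\times[0,1]$ the second moment
\[
\Theta+S+\sum_\mu\gamma_\mu\Pi_\mu=\Theta+\lambda\,\Id .
\]

By \eqref{split}, all our families together have mean velocity $U$ and second moment $U\otimes U+R$ on $Q\times[0,1]$. Only finitely many of them have odd index, and the profiles of the others are uniformly bounded. Thus \eqref{rates} implies \eqref{summable}, and Proposition \ref{super} completes the proof.\qed

\subsection{Proof of the Theorems and of Corollary \ref{ns}}\label{conclusion}

By Lemma \ref{l:smooth} and a diagonal argument, every pair $(U,R)$ as in Proposition \ref{key} is generated on $Q\times[0,1]$ by smooth solutions of \eqref{euler}. The scaling $v(x,t)\mapsto Tv(x,Tt)$ allows us to assume $T=1$.

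\subsubsection{Proof of Theorem \ref{main}}

For a smooth curve $X$ and $L>0$, the change of variables
\begin{equation}\label{galilei}
v(x,t)=\dot X(t)+L\,v'(y,t),\qquad p(x,t)=L^2p'(y,t)-\ddot X(t)\cdot x,\qquad y=\frac{x-X(t)}L,
\end{equation}
preserves \eqref{euler}. It also preserves \eqref{sub} if we set $R=L^2R'$, and it is compatible with Definition \ref{d:gen}. For small $L$ we thus obtain a smooth solution of \eqref{sub} on $3Q\times[0,1]$, namely
\[
U'(y,t)=\frac{U(X(t)+Ly,t)-U(X(t),t)}{L},\qquad R'(y,t)=\frac{R(X(t)+Ly,t)}{L^2}.
\]
Here we used that $X$ is a particle path.

Put $R_0(t)=L^{-2}R(X(t),t)$ and $R_1=R'-R_0$. There are constants $C,c>0$, depending on $U$, $R$, $X$ and $N$ but not on $L$, such that
\[
\norm{U'}_N\le C,\qquad\norm{R_1}_N\le CL^{-1},\qquad R_0(t)\ge cL^{-2}\,\Id .
\]
The last inequality holds because the subsolution is strict. Hence \eqref{dom} is satisfied for small $L$, and $(U',R')$ is generated on $Q\times[0,1]$ by smooth solutions. Their images under \eqref{galilei} generate $(U,R)$ on $\mathcal D$.\qed

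\subsubsection{Proof of Theorem \ref{large}}

Using \eqref{galilei} with $X=0$, we may assume $L=1$. The first assertion is then Proposition \ref{key} with $R_0=c\,\Id$ and $R_1=R$. Given any smooth divergence-free $U$, the diagonal matrix field with entries
\[
R_{aa}=-\int_0^{x_a}\bigl(\partial_tU+\dv(U\otimes U)\bigr)_a\,dx_a
\]
solves \eqref{sub} with $P=0$. This gives the second assertion.\qed

\subsubsection{Proof of Theorem \ref{steady}}

Let $\T^3=\R^3/\Z^3$. Fix $w_0,g_0\in C_c^\infty(0,9)$ such that $w_0$ and $\frac12g_0^2$ have mean value $1$ on $(0,9)$, and let $a_0$ be the mean value of $w_0^2$. For constants $F$ and $G$ we replace \eqref{pipe} by the columnar flow
\[
v=F\,w_0(m)\,e+G\,g_0(m)\,e_\theta,\qquad p=-G^2\int_m^\infty\frac{g_0^2(m')}{2m'}\,dm' .
\]
This is a smooth stationary solution supported in $\{m\le9\}$. It satisfies $|v|\le C(|F|+|G|)$, and its mean values are
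\[
V=Fe,\qquad M=a_0F^2\,\Pi_e+G^2\,(\Id-\Pi_e).
\]

Repeat the proof of Proposition \ref{super} with these flows and with continuous, $\Z^3$-periodic, uniformly bounded profiles $F_j(x)$, $G_j(x)$. This time we keep the squares in $E^n_j$ which lie in the interior of a fixed fundamental domain for the projection of $\Z^3$ onto $e_j^\perp$, and we repeat the pipes periodically. We find that $\sum_j\varphi_j(V_j,M_j)$ is the weak* limit of pairs $(v_n,v_n\otimes v_n)$, where the $v_n$ are uniformly bounded smooth stationary solutions on $\T^3$.

We use the modes with $l=0$, the phases $2\pi k\cdot x$, and the indices and weights of Step 1 in the proof of Proposition \ref{key}. Expand $U=\sum_\mu\re(c_\mu e^{2\pi ik\cdot x})e_\mu$ with rapidly decreasing $c_\mu$. Give the family $(\mu,0)$ the profiles $F_\mu=\varphi_\mu^{-1}\re(c_\mu e^{2\pi ik\cdot x})$ and $G=0$. These families have mean velocity $U$. Their second moment $\Sigma^2=a_0\sum_\mu\varphi_\mu F_\mu^2\,\Pi_\mu$ is smooth and divergence-free.

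For $\Theta=U\otimes U+R-\Sigma^2$, the field $\Theta+P\,\Id$ is therefore divergence-free on $\T^3$. So $\Theta$ has an expansion as in Lemma \ref{modes}b) with rapidly decreasing coefficients. Step 4 now applies with $\hat K_2$ replaced by $a_0$, $\hat K_3$ by $1$, and $\lambda$ by $c$. For large $c$ it produces the second moment $\Theta+c\,\Id$ and no mean velocity, with uniformly bounded profiles. This proves the first assertion. For the second, take $R=-U\otimes U$ and $P=0$.\qed

\subsubsection{Proof of Corollary \ref{ns}}

Let $(v_n)$ be a sequence of pipe systems given by Proposition \ref{key}. By Lemma \ref{l:smooth} there are $\varepsilon_n\downarrow0$ such that, for every $\varepsilon\le\varepsilon_n$, some smooth Navier--Stokes solution with viscosity $\varepsilon$ lies within $1/n$ of $v_n$ on $Q\times[0,1]$. For $\varepsilon_{n+1}<\varepsilon\le\varepsilon_n$ we call this solution $v^\varepsilon$. The family $(v^\varepsilon)$ generates the same pair as $(v_n)$. The time scaling and the transformation \eqref{galilei} only multiply the viscosity by a constant, so the claim follows for Theorems \ref{main} and \ref{large}.

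In the case of Theorem \ref{steady}, we solve the unforced Navier--Stokes equations on $\T^3$ with datum $v_n$. By the estimate in Step 3 of the proof of Lemma \ref{l:smooth}, for small $\varepsilon$ the solution is smooth on $[0,T]$ and stays within $1/n$ of $v_n$. We conclude in the same way.\qed

\end{document}
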